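\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\Av}{\mathrm A}
\newcommand{\one}{\mathbf 1}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}

\begin{document}

\title{\bf\Large $L^p$ Estimates for Hilbert Transforms and Maximal Operators along Variable Polynomial Curves in All Dimensions
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B20; Secondary 42B25.
\endgraf {\it Key words and phrases.} Hilbert transform, maximal operator, one-variable vector field, variable polynomial curve, higher codimension.}}
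\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad Let $P(x,t)$ be an $\R^m$-valued polynomial in $t$ whose coefficients are arbitrary measurable functions of $x$. Linear terms are allowed and no curvature is assumed. For every $p\in(1,\infty)$, we show that the Hilbert transform
$$\int_{\varepsilon<|t|<R}f(x-t,y-P(x,t))\,\frac{dt}{t}$$
and the corresponding maximal operator have $L^p(\R^{1+m})$ norms at most $C[\log\log(16R/\varepsilon)]^A$, independently of the coefficients. The same holds for singular integrals along polynomial surfaces of any dimension and codimension. In particular, the estimates conjectured by Stein and Zygmund hold, up to a power of the iterated logarithm, for all one-variable vector fields in all dimensions.}
\end{minipage}
\end{center}

\section{Introduction}

Fix positive integers $n,m,d$ and measurable functions $u_\beta:\R^n\to\R^m$, and put
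\begin{equation}\label{eq:P}
P(x,t):=\sum_{1\le|\beta|\le d}u_\beta(x)t^\beta,\qquad x,t\in\R^n.
\end{equation}
Let $\Omega\in C^1(\mathbb S^{n-1})$ have mean zero, and let $0<\varepsilon<R<\infty$. The \emph{singular integral along the variable surface $(t,P(x,t))$} is
\begin{equation}\label{eq:H}
H_P^{\varepsilon,R}f(x,y):=\int_{\varepsilon<|t|<R}f(x-t,y-P(x,t))\,\frac{\Omega(t/|t|)}{|t|^n}\,dt,\qquad (x,y)\in\R^n\times\R^m .
\end{equation}
When $n=1$, it is the truncated Hilbert transform along a variable curve in $\R^{1+m}$. The associated \emph{maximal operator} is
\begin{equation}\label{eq:M}
M_P^{\varepsilon,R}f(x,y):=\sup_{\varepsilon\le r\le R}\frac1{r^n}\int_{|t|<r}|f(x-t,y-P(x,t))|\,dt .
\end{equation}
We begin with the results, comment on them, and then describe the background.

\begin{theorem}\label{thm:H}
Let $p\in(1,\infty)$. There are constants $A=A(n,m,d,p)$ and $C=C(n,m,d,p,\Omega)$ such that, for all $P$ as in \eqref{eq:P}, all $0<\varepsilon<R$ and all $f\in L^p(\R^{n+m})$,
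$$\|H_P^{\varepsilon,R}f\|_{L^p(\R^{n+m})}\le C\Big[\log\log\frac{16R}{\varepsilon}\Big]^A\|f\|_{L^p(\R^{n+m})}.$$
\end{theorem}

\begin{theorem}\label{thm:M}
For every $p\in(1,\infty)$, the estimate of Theorem \ref{thm:H} also holds for $M_P^{\varepsilon,R}f$ and for the maximal truncation $\sup_{\varepsilon\le r<r'\le R}|H_P^{r,r'}f|$.
\end{theorem}

It follows that a doubly logarithmic amount of smoothness is enough for differentiation.

\begin{corollary}\label{cor}
Let $p\in(1,\infty)$ and let $A$ be the exponent in Theorem \ref{thm:M}. Suppose that $f\in L^p(\R^{n+m})$ and that $\|f(\cdot+w)-f\|_p=O([\log\log(1/|w|)]^{-A-1})$ as $w\to0$. Then, for almost every $(x,y)$,
$$\lim_{r\to0}\frac1{r^n}\int_{|t|<r}|f(x-t,y-P(x,t))-f(x,y)|\,dt=0.$$
\end{corollary}

Below, $C$ denotes constants depending only on $n,m,d$, the exponents in use and fixed auxiliary functions. We write $X\ls Y$ for $X\le CY$, and $X\approx Y$ for $X\ls Y\ls X$.

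\begin{remark}
The theorems cover the following cases, with all coefficients merely measurable.
\begin{enumerate}
\item[\rm(i)] Straight lines in the direction of a one-variable vector field $(1,u_1(x),\dots,u_m(x))$ on $\R^{1+m}$.
\item[\rm(ii)] Plane curves $(t,u_1(x)t+u_2(x)t^2+\dots+u_d(x)t^d)$, in which flat and curved behavior are mixed.
\item[\rm(iii)] Space curves $(t,u(x)\gamma(t))$, where $\gamma:\R\to\R^m$ is polynomial and $u(x)$ is any $m\times m$ matrix.
\end{enumerate}
\end{remark}

\begin{remark}\label{rem:loss}
Minkowski's inequality bounds both operators by $C\log(2R/\varepsilon)$. On $L^2$, the operator \eqref{eq:H} is bounded uniformly, by Plancherel's theorem in $y$ and the polynomial Carleson theorem \cite{L1,ZK}. Interpolation then gives the bound $C[\log(2R/\varepsilon)]^{|1-2/p|}$ for \eqref{eq:H}. The Rademacher--Menshov argument gives Theorem \ref{thm:M} for $M_P^{\varepsilon,R}$ when $p\ge2$. For $m\ge2$ and general measurable coefficients, we know of no earlier estimate beyond these and their interpolants, even for straight lines in $\R^3$.

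We expect that one can take $A=0$. \emph{This is not proved here.} In particular, our theorems do not contain the uniform planar results quoted below.
\end{remark}

\begin{remark}
In the plane one uses a Littlewood--Paley decomposition in $y$, which does not depend on $P$. For $m\ge2$ the relevant sets in the $y$-space are eccentric convex bodies whose orientation changes with the position and the scale. No fixed decomposition fits them all.

We argue by induction on $m$. When the last frequency variable is confined to one annulus, the operator is negligible except where many of the surfaces are nearly tangent to one family of hypersurfaces. There the inductive hypothesis applies (Theorem \ref{thm:annulus}).

To sum over the annuli, we sample frequencies at random according to the energy of $f$. This attaches to each $x$ a decreasing sequence of convex bodies in $\R^m$. On each cube, the number of different bodies is only polynomial in the number of scales (Proposition \ref{prop:system}). Exponential tail estimates then reduce the cost of this number to its logarithm (Proposition \ref{prop:vector}).

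Several tools are borrowed. Selection by density goes back to Fefferman \cite{F}, and to Lie \cite{L1} for polynomial phases. The symmetry argument in the sampling is that of Clarkson \cite{Cl}. The stopping time in Lemma \ref{lem:horizontal} is Lerner's \cite{Le}. Lemma \ref{lem:vertical} uses Rota's dilation \cite{R} and a martingale John--Nirenberg argument as in \cite{G}. Exponential estimates have been used before to control many directions at once, for instance by Demeter \cite{D}. The final iteration in $p$ is of the type introduced by Nagel, Stein and Wainger \cite{NSW}.
\end{remark}

The first source of the problem is the case of straight lines. Zygmund and Stein conjectured that the maximal operator and the Hilbert transform along a Lipschitz vector field, restricted to short lengths, are of weak type $(2,2)$; see \cite{LL} and the survey \cite{DP}. For one-variable fields in the plane, Bateman \cite{B} proved single annulus bounds for the Hilbert transform for all $p\in(1,\infty)$. Bateman and Thiele \cite{BT} bounded the full operator for $p\in(3/2,\infty)$. For planar Lipschitz fields, Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} reduced the problem to one frequency band, and the recent preprint \cite{O} proves the $L^2$ bound. All of these results are two-dimensional.

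The second source is the curved case. Guo, Hickman, Lie and Roos \cite{GHLR} obtained uniform $L^p$ bounds along $(t,u(x)|t|^\alpha)$ for $0<\alpha\ne1$. Yu and Li \cite{YL}, whose paper is our starting point, replaced the power by a convex function obeying curvature conditions. Lie \cite{L2} and Wan \cite{W} treated sums of powers with independent measurable coefficients. These results are also planar, and they exclude the linear term. Lie \cite{L2} raised the problem of treating polynomials with the linear term included, so as to unify the flat and curved theories. In higher codimension, the general theorems of \cite{CNSW,SS} require smooth or analytic dependence on the base point.

Section \ref{sec:2} states a dyadic form of Theorem \ref{thm:H}, proves some lemmas, and deduces Theorem \ref{thm:M} and Corollary \ref{cor} from the dyadic form. Section \ref{sec:3.1} contains the single annulus estimate, and Section \ref{sec:3.2} completes the induction.

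\section{Proof of Theorem \ref{thm:M}}\label{sec:2}

Let $N\ge8$ be an integer, the number of scales. Scale indices range over $0,\dots,N-1$ unless stated otherwise. We write
$$X\la Y\quad\text{if}\quad X\le C(\log N)^CY.$$
Let $\D_k$ be the set of dyadic cubes in $\R^n$ of side $2^{-k}$, and let $I_k(x)\in\D_k$ be the cube containing $x$. Put $\langle F\rangle_{E,r}:=(|E|^{-1}\int_E|F|^r)^{1/r}$ and $\langle F\rangle_E:=\langle F\rangle_{E,1}$. The Hardy--Littlewood maximal operator on $\R^n$ is denoted by $M$.

We call complex-valued kernels $K_k\in C^1(\R^n)$ \emph{admissible} if
$$\operatorname{supp}K_k\subset\{|t|\le2^{-k}\},\qquad|K_k|\le2^{kn},\qquad|\nabla K_k|\le2^{k(n+1)},\qquad\int K_k=0 .$$
This property is preserved when each $K_k$ is multiplied by a number of modulus at most one. Let $\mathcal P_m$ be the space of polynomial maps $\R^n\to\R^m$ of degree at most $d$. For $Q\in\mathcal P_m$, set
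$$T_k^Qf(x,y):=\int_{\R^n}K_k(x-z)f(z,y+Q(z)-Q(x))\,dz .$$
A \emph{field} is a measurable map $x\mapsto Q_x\in\mathcal P_m$. Given a field, define $T_kf(x,\cdot):=T_k^{Q_x}f(x,\cdot)$ and
$$T:=\sum_kT_k,\qquad \mathcal Mf(x,y):=\max_k\frac1{|3I_k(x)|}\int_{3I_k(x)}|f(z,y+Q_x(z)-Q_x(x))|\,dz .$$
If $p\in[1,\infty]$ and $F(x):=\|f(x,\cdot)\|_p$, then
\begin{equation}\label{eq:trivial}
\|T_k^Qf(x,\cdot)\|_p\le|K_k|*F(x)\ls\langle F\rangle_{3I_k(x)} .
\end{equation}
Thus each $T_k$ is bounded on $L^p$, with norm $O(1)$.

We say that $p$ is \emph{$m$-good} if $\|T\|_{L^p(\R^{n+m})\to L^p(\R^{n+m})}\la1$, uniformly over $N$, admissible kernels and fields. The dyadic form of Theorem \ref{thm:H} is the following.

\begin{theorem}\label{thm:dyadic}
For every $m\ge0$, every $p\in(1,\infty)$ is $m$-good.
\end{theorem}

For $p<\infty$, the map $Q\mapsto T_k^Qf(x,\cdot)\in L^p(\R^m)$ is continuous. Hence the bound $\|T\|_{p\to p}\le B$ for all fields with \emph{finite range} is equivalent to
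\begin{equation}\label{eq:sup}
\Big\|\sup_Q\Big\|\sum_kT_k^Qf(x,\cdot)\Big\|_p\Big\|_{L^p(dx)}\le B\|f\|_p ,
\end{equation}
which implies the same bound for all fields. We therefore assume that fields have finite range whenever this is convenient. The same equivalence holds if $Q$ is restricted to a subset of $\mathcal P_m$.

\subsection{Some lemmas}

Write $e(\theta):=e^{2\pi i\theta}$ and $\kappa(\theta):=\min\{N,|\theta|^{-1}\}$. All integrals in $\theta$ are over $[-\frac12,\frac12]$, so $\kappa\ge1$ and $\int\kappa\ls\log N$. For any set $\mathcal J$ of at most $N$ consecutive integers,
\begin{equation}\label{eq:dirichlet}
\one_{\mathcal J}(k)=\int D_{\mathcal J}(\theta)e(k\theta)\,d\theta,\qquad D_{\mathcal J}(\theta):=\sum_{\nu\in\mathcal J}e(-\nu\theta),\qquad|D_{\mathcal J}|\le\kappa .
\end{equation}

Fix $\psi\in C_c^\infty((-1,1))$ with $\int\psi=0$, $\|\psi\|_1=1$ and $\widehat\psi(\eta)\ne0$ for $\frac12\le|\eta|\le2$. Let $e_m$ be the last coordinate vector of $\R^m$. For $\lambda\in2^{\mathbb Z}$, put
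$$S_\lambda f(x,y):=\int\lambda\psi(\lambda s)f(x,y-se_m)\,ds,$$
and let $S_\infty$ be the identity. These operators commute with $T_k$. Littlewood--Paley theory in the last variable gives
\begin{equation}\label{eq:LP}
\|f\|_p\approx\|(S_\lambda f)_{\lambda\in2^{\mathbb Z}}\|_{L^p(\ell^2)}\approx\|(S^3_\lambda f)_{\lambda\in2^{\mathbb Z}}\|_{L^p(\ell^2)},\qquad1<p<\infty .
\end{equation}

Let $q$ be a real polynomial of degree at most $d$, and let $I\in\D_k$ have center $c_I$. Expand $q(c_I+2^{-k}w)=\sum_\beta c_\beta w^\beta$ and set $\|q\|_I:=\max_{\beta\ne0}|c_\beta|$. Then
\begin{equation}\label{eq:grad}
\sup_{3I}|\nabla q|\ls2^k\|q\|_I .
\end{equation}

The first lemma is the only oscillatory estimate that we need.

\begin{lemma}\label{lem:TT}
Let $I\in\D_k$, $E\subset I$, $\mu>0$ and $\Delta\ge1$. Let $q_x$ be real polynomials of degree at most $d$, depending measurably on $x$. Suppose that $|\{x'\in E:\|q_x-q_{x'}\|_I\le\Delta\}|\le\mu|I|$ for all $x\in E$. Then
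$$\int_E\Big|\int K_k(x-z)e^{iq_x(z)}g(z)\,dz\Big|^2dx\ls(\mu+\Delta^{-1/d})\int_{3I}|g|^2 .$$
\end{lemma}

\begin{proof}
The van der Corput estimate \cite[Proposition 2.1]{SW} states that
$$\Big|\int e^{i\sum_{|\beta|\le d} c_\beta w^\beta}\varphi(w)\,dw\Big|\ls\Big(\max_{\beta\ne0}|c_\beta|\Big)^{-1/d}\|\varphi\|_{C^1}$$
for real $c_\beta$ and $\varphi$ supported in a fixed ball. Compose the operator in the lemma with its adjoint. After rescaling, the resulting kernel on $E\times E$ is bounded by $C|I|^{-1}(1+\|q_x-q_{x'}\|_I)^{-1/d}$. Schur's test finishes the proof.
\end{proof}

In the next lemma, $(\mathcal F_k)_{0\le k<N}$ is an increasing filtration on a measure space that is $\sigma$-finite on $\mathcal F_0$, and $\E_k$ denotes conditional expectation. Stopping times $0=\tau_0\le\tau_1\le\cdots$, with values in $\{0,\dots,N-1,\infty\}$, are called \emph{sparse} if they increase strictly while finite and
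$$\E_k\one_{\{\tau_{i+1}<\infty\}}\le\tfrac12\quad\text{on }\{\tau_i=k\}.$$

\begin{lemma}\label{lem:sparse}
Let $(\tau_i)$ be sparse and let $L\ge1$ be an integer. There are sets $E_k$ with $\E_k\one_{E_k}\le2^{-L}$ such that, for all nonnegative $a_k$,
\begin{equation}\label{eq:sparse}
\sum_{i:\ \tau_i<\infty}a_{\tau_i}\le(L+1)\max_ka_k+N^2\sum_ka_k\one_{E_k}.
\end{equation}
Moreover, if the functions $a^\lambda$ are $\mathcal F_k$-measurable, $\E_k\one_{E^\lambda}\le2^{-L}$ and $1\le p\le s<\infty$, then
\begin{equation}\label{eq:thin}
\|(a^\lambda\one_{E^\lambda})_\lambda\|_{L^p(\ell^s)}\le2^{-L/s}\|(a^\lambda)_\lambda\|_{L^p(\ell^s)} .
\end{equation}
\end{lemma}

\begin{proof}
Take $E_k:=\bigcup_i\{\tau_i=k,\ \tau_{i+L}<\infty\}$. Sparseness gives $\E_k\one_{E_k}\le2^{-L}$.

At a given point, let $a^*$ be the largest term on the left of \eqref{eq:sparse}, and let $i$ be the first index with $a_{\tau_i}\ge a^*/N$. The earlier terms add up to at most $a^*$. If $\tau_{i+L}=\infty$, the other terms add up to at most $La^*$. If not, the point lies in $E_{\tau_i}$, and they add up to at most $Na^*\le N^2a_{\tau_i}$. This proves \eqref{eq:sparse}.

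Inequality \eqref{eq:thin} follows from the conditional Jensen inequality for the concave function $t\mapsto t^{p/s}$.
\end{proof}

We apply this lemma twice, first in the variable $x$ and then in the variable $y$.

\begin{lemma}\label{lem:horizontal}
Let $1<r<\infty$, $\mathcal V\subset\mathcal P_m$, $\lambda\in2^{\mathbb Z}\cup\{\infty\}$ and $B\ge1$. Suppose that, for all $\theta$ and all $h\in L^r(\R^{n+m})$,
$$\Big\|\sup_{Q\in\mathcal V}\Big\|\sum_ke(k\theta)T_k^QS_\lambda h(x,\cdot)\Big\|_r\Big\|_{L^r(dx)}\le B\|h\|_r .$$
Put $\rho:=r-(r-1)/\log N$. For $h\in L^r$, let $F(x):=\|h(x,\cdot)\|_r$, $a_k(x):=\langle F\rangle_{3I_k(x),\rho}$ and
$$\Gamma h(x):=\sup_{Q\in\mathcal V}\ \max_{0\le j\le l\le N}\Big\|\sum_{j\le k<l}T_k^QS_\lambda h(x,\cdot)\Big\|_r .$$
Then, for each integer $L\ge1$, there are sets $E_k\subset\R^n$ with $|E_k\cap I|\le2^{-L}|I|$ for all $I\in\D_k$, such that
$$\Gamma h\ls B\log N\Big(L\max_ka_k+N^2\sum_ka_k\one_{E_k}\Big)\quad\text{almost everywhere.}$$
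\end{lemma}

\begin{proof}
Let $B':=B\log N$. By \eqref{eq:dirichlet} and \eqref{eq:trivial}, we have $\|\Gamma h\|_r\ls B'\|F\|_r$ and $\|\Gamma h\|_1\ls N\|F\|_1$. Given $t>0$, split $h$ according to whether $F$ exceeds $tN^{1/(r-1)}$. Since $N^{(r-\rho)/(r-1)}=e$, we obtain
\begin{equation}\label{eq:weak}
|\{\Gamma h>B't\}|\ls t^{-r}\int_{F\le tN^{1/(r-1)}}F^r+\frac Nt\int_{F>tN^{1/(r-1)}}F\ls t^{-\rho}\int F^\rho .
\end{equation}

Define $\Gamma_j$ like $\Gamma h$, but with the lower index $j$ fixed, and let $\Gamma_j:=0$ for $j\ge N$. Then $\Gamma h\le2\Gamma_0$. On a cube $I\in\D_j$, the function $\Gamma_j$ depends only on $h\one_{3I}$. By \eqref{eq:weak}, for a large constant $C$ the set
$$E:=\{x\in I:\ \Gamma_j(x)>CB'a_j(x)\ \text{ or }\ M(F\one_{3I})(x)>Ca_j(x)\}$$
has measure at most $2^{-n-2}|I|$. Consider the maximal dyadic cubes $I'\subset I$ with $|E\cap I'|>2^{-n-1}|I'|$. They are proper subcubes of $I$, they cover $E$ up to a null set, and their total measure is at most $|I|/2$. By maximality, each contains a point $x^*\notin E$.

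Let $I'\in\D_{j'}$ be such a cube and let $x\in I'$. The translation by $Q(x)$ is common to all $k$ and does not affect norms in $y$. Once it is removed, $x$ enters only through $K_k(x-z)$. For $j\le k<j'$, replacing $x$ by $x^*$ changes the $k$th term, in $L^r(dy)$, by at most
$$C2^{k-j'}M(F\one_{3I})(x^*)\ls2^{k-j'}a_j .$$
Hence $\Gamma_j\le CB'a_j+\Gamma_{j'}$ on $I'$, while $\Gamma_j\le CB'a_j$ almost everywhere off these cubes. Iterating from $j=0$ gives $\Gamma_0\ls B'\sum_ia_{\tau_i}$, where the $\tau_i$ are sparse for the dyadic filtration. Now apply Lemma \ref{lem:sparse}.
\end{proof}

A \emph{body} is a compact convex subset of $\R^m$ that is symmetric about $0$ and has nonempty interior. Let $\Av_Gg(y)$ be the mean of $g$ over $y+G$. For bodies $G_0,\dots,G_{N-1}$ with $2G_{k+1}\subset G_k$, define
\begin{equation}\label{eq:Pi}
\Pi_k:=(\Av_{G_k}\Av_{G_{k+1}}\cdots\Av_{G_{N-1}})^2 .
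\end{equation}
This is convolution with a probability measure supported in $4G_k$.

\begin{lemma}\label{lem:vertical}
Let $1<r<\infty$ and $1\le p\le s<\infty$. For functions $u_k$ on $\R^m$, write $U_{k,\theta}:=\sum_{l\ge k}e(l\theta)u_l$. Then
\begin{equation}\label{eq:vert1}
\Big\|\sum_k\Pi_ku_k\Big\|_r\ls\int\kappa(\theta)\|U_{0,\theta}\|_r\,d\theta .
\end{equation}
For families $u_k^\lambda$, with the corresponding $U^\lambda_{k,\theta}$,
\begin{equation}\label{eq:vert2}
\Big\|\Big(\sum_k\Pi_ku^\lambda_k\Big)_\lambda\Big\|_{L^p(\ell^s)}\ls\log N\int\kappa(\theta)\Big\|\Big(\max_k\big(\Av_{4G_k}|U^\lambda_{k,\theta}|^r\big)^{1/r}\Big)_\lambda\Big\|_{L^p(\ell^s)}d\theta .
\end{equation}
The constants do not depend on the bodies.
\end{lemma}

\begin{proof}
Give $y$ Lebesgue measure, and let $\xi_k$ be independent and uniformly distributed in $G_k$. Put $y_k:=y+\xi_k+\dots+\xi_{N-1}$. Let $\mathcal F_k$ be generated by $y_0,\dots,y_k$, or equivalently by $y_k,\xi_0,\dots,\xi_{k-1}$. By translation invariance and symmetry, a function $u$ of $y$ satisfies
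$$\E_ku=(\Av_{G_k}\cdots\Av_{G_{N-1}}u)(y_k).$$
The kernel here is supported in $2G_k$ and bounded by $|G_k|^{-1}$, and $y_k-y\in2G_k$. Therefore
\begin{equation}\label{eq:dilation}
\E[\E_ku\mid y]=\Pi_ku(y),\qquad\E_k|u|\le4^m\Av_{4G_k}|u|(y).
\end{equation}
By the first identity it suffices to estimate $Z_0$, where $Z_k:=\sum_{l\ge k}\E_lu_l$ and $Z_N:=0$.

Fix $k$. Let $d_k:=\E_k$ and $d_j:=\E_j-\E_{j-1}$ for $j>k$, so that $\E_l=\sum_{k\le j\le l}d_j$. Applying \eqref{eq:dirichlet} to $\one_{[0,N)}(l-j)$, we get
$$Z_k=\int D_{[0,N)}(\theta)\Big(\sum_{j\ge k}e(-j\theta)d_j\Big)U_{k,\theta}\,d\theta .$$
Martingale transforms with bounded multipliers are bounded on $L^r$ \cite{Bu}. With $k=0$, this proves \eqref{eq:vert1}. We also use this bound conditionally on $\mathcal F_k$, together with $u_k=\int e(-k\theta)U_{k,\theta}\,d\theta$, to obtain
\begin{equation}\label{eq:w}
w_k:=\E_k(|Z_k|+|Z_{k+1}|)\ls\int\kappa(\theta)\big(\E_k|U_{k,\theta}|^r\big)^{1/r}d\theta .
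\end{equation}

Let $\tau_0:=0$. On $\{\tau_i=k\}$, let $\tau_{i+1}$ be the first $j>k$ with $\E_j|Z_k|>2w_k$. These stopping times are sparse, by Doob's inequality. If $\tau_{i+1}=\infty$, then $|Z_k|\le2w_k$. If $\tau_{i+1}=j<\infty$, then, because $Z_k-Z_j$ is $\mathcal F_{j-1}$-measurable,
$$|Z_k-Z_j|\le\E_{j-1}|Z_k|+\E_{j-1}|Z_j|\le2w_k+w_{j-1}.$$
Thus $|Z_0|\le3\sum_ia_{\tau_i}$, where $a_k:=\max_{j\le k}w_j$.

Do this for every $\lambda$, and apply Lemma \ref{lem:sparse} with $L\approx\log N$ so large that $N^32^{-L/s}\le1$. The result is
$$\|(Z_0^\lambda)_\lambda\|_{L^p(\ell^s)}\ls\log N\,\|(\max_kw_k^\lambda)_\lambda\|_{L^p(\ell^s)} .$$
Now \eqref{eq:vert2} follows from \eqref{eq:w} and \eqref{eq:dilation}.
\end{proof}

Finally, let $\sigma$ be a segment centered at $0$ and let $\Av_\sigma$ be the mean over it. Put $c(G,\sigma):=|\sigma\cap G|/(|\sigma||G|)$, where subsets of $\sigma$ are measured by length. If $\sigma=\{0\}$, then $\Av_\sigma$ is the identity and $c(G,\sigma):=1/|G|$.

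\begin{lemma}\label{lem:segment}
For every body $G$ and every $g\ge0$,
$$\Av_G\Av_\sigma g(y)\le c(G,\sigma)\int_{y+G+\sigma}g\le2^{m+1}\Av_{2G}\Av_{2\sigma}g(y).$$
\end{lemma}

\begin{proof}
The case $\sigma=\{0\}$ is clear. Otherwise, the kernel of $\Av_G\Av_\sigma$ at $w$ equals $|\sigma\cap(w+G)|/(|\sigma||G|)$. Among parallel chords of $G$ the central one is the longest, which gives the first inequality. If $w\in s_0+G$ with $s_0\in\sigma$, then $2\sigma\cap(w+2G)$ contains $s_0+(\sigma\cap G)$. This gives the second.
\end{proof}

\subsection{$L^p(\R^{n+m})$ estimate for the maximal operators}

The following lemma is also used inside the induction of Section \ref{sec:3}.

\begin{lemma}\label{lem:max}
If $p$ is $m$-good, then
$$\Big\|\max_{0\le j\le l\le N}\Big|\sum_{j\le k<l}T_kf\Big|\Big\|_p+\|\mathcal Mf\|_p\la\|f\|_p .$$
\end{lemma}

\begin{proof}
By \eqref{eq:dirichlet}, every partial sum is bounded pointwise by $\int\kappa(\theta)|\sum_ke(k\theta)T_kf|\,d\theta$. This gives the first bound.

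For the second, take $\phi\in C_c^\infty(\R^n)$ with $\phi\ge\one_{[-2,2]^n}$, and put $\phi_k:=2^{kn}\phi(2^k\cdot)$. After a fixed dilation in $x$, which preserves the class of fields, the differences $\phi_{k+1}-\phi_k$ are constant multiples of admissible kernels. Write $\phi_l=\phi_0+\sum_{k<l}(\phi_{k+1}-\phi_k)$ and apply the first bound to $|f|$. The term $\phi_0$ is handled by Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:H} and \ref{thm:M}, assuming Theorem \ref{thm:dyadic}]
By dilation we may take $R=1$. Let $N:=8+\lceil\log_2(1/\varepsilon)\rceil$, so that $\log N\approx\log\log(16/\varepsilon)$. Let $Q_x(z):=-P(x,x-z)$. Then $M_P^{\varepsilon,1}f\ls\mathcal Mf$.

Choose a smooth radial $\chi$, equal to $1$ on $\{|t|\le\frac12\}$ and supported in the unit ball. The kernels
$$K_k(t):=\Omega(t/|t|)|t|^{-n}\big[\chi(2^kt)-\chi(2^{k+1}t)\big]$$
are admissible up to a constant factor. For $\varepsilon\le r<r'\le1$, the function $H_P^{r,r'}f$ differs from a partial sum $\sum_{j\le k<l}T_kf$ by at most $C\mathcal Mf$. Lemma \ref{lem:max} completes the proof.
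\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $h_i:=\exp(-\exp2^i)$ and $r_i:=h_i^{n+m+2}$, and let $f_i$ be a mollification of $f$ at scale $h_i$. With constants depending on $f$,
$$\|f-f_i\|_p\ls2^{-i(A+1)},\qquad\|\nabla f_i\|_\infty\ls h_i^{-n-m-1}.$$
For $r_{i+1}\le r\le r_i$, the average in the corollary is therefore at most
$$M_P^{r_{i+1},r_i}(f-f_i)(x,y)+C|f-f_i|(x,y)+C_xh_i,$$
where $C_x<\infty$. By Theorem \ref{thm:M}, the first two terms have $L^p$ norm $O(2^{-i})$. Hence they tend to zero almost everywhere.
\end{proof}

\section{Proof of Theorem \ref{thm:H}}\label{sec:3}

It remains to prove Theorem \ref{thm:dyadic}. For $m=0$, the operator $T$ is convolution with $\sum_kK_k$, and Calder\'on--Zygmund theory bounds it uniformly in $N$. From now on $m\ge1$, and \emph{we assume that every $p\in(1,\infty)$ is $(m-1)$-good}. We write $y=(y',y_m)$, $\eta=(\eta',\eta_m)$, $Q=(Q',Q^m)$ and $\vartheta_p:=2\min\{1/p,1-1/p\}$. A hat denotes the Fourier transform in $y$, so that
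\begin{equation}\label{eq:fourier}
|\widehat{T_kf}(x,\eta)|=\Big|\int K_k(x-z)e^{i\eta\cdot Q_x(z)}\widehat f(z,\eta)\,dz\Big| .
\end{equation}

\subsection{Single annulus $L^p(\R^{n+m})$ estimate for the operator $T$}\label{sec:3.1}

\begin{theorem}\label{thm:annulus}
For every $p\in(1,\infty)$ we have $\|TS_\lambda f\|_p\la\|f\|_p$, uniformly over $\lambda\in2^{\mathbb Z}$, admissible kernels and fields.
\end{theorem}

\begin{proof}
Let $D$ be the number of multi-indices with $1\le|\beta|\le d$, and put
$$\delta:=N^{-1/\vartheta_p},\qquad\Delta:=\delta^{-2d},\qquad\mu:=\delta^2(\delta^2/\Delta)^D .$$
We select disjoint subsets of $\R^n$, going through the generations $k=0,1,\dots,N-1$ in order. Let $I\in\D_k$. Suppose that there are $a\in\R^{m-1}$ and a real polynomial $q$ of degree at most $d$ such that the set of not yet selected $x\in I$ with
\begin{equation}\label{eq:slab}
\|Q_x^m+a\cdot Q_x'-q\|_I\le\delta/\lambda
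\end{equation}
has measure greater than $\mu|I|$. Then we select this set, call it $X$, and put $I_X:=I$. We repeat this as long as possible, which is at most $1/\mu$ times for each $I$. Let $k(x)$ be the generation in which $x$ is selected, with $k(x):=N$ if there is none.

\emph{The scales $k<k(x)$.} Fix $I\in\D_k$ and let $E:=\{x\in I:k<k(x)\}$. If $|\eta_m|\le\delta\lambda$, the symbol of $S_\lambda$ is $O(\delta)$. If $|\eta_m|>\delta\lambda$, put $a:=\eta'/\eta_m$. For fixed $x$, the condition $\|\eta\cdot(Q_x-Q_{x'})\|_I\le\Delta$ confines $Q^m_{x'}+a\cdot Q'_{x'}$ to a ball of radius $\Delta/(\delta\lambda)$. This ball is covered by $O((\Delta/\delta^2)^D)$ balls of radius $\delta/\lambda$. Since the selection in $I$ has stopped, the set of such $x'\in E$ has measure $O(\delta^2|I|)$.

By \eqref{eq:fourier}, Lemma \ref{lem:TT} and Plancherel's theorem, the operator $\one_{\{k<k(x)\}}T_kS_\lambda$ has $L^2$ norm $O(\delta)$. Interpolation with \eqref{eq:trivial} shows that its $L^p$ norm is $O(\delta^{\vartheta_p})=O(1/N)$. So the sum over $k$ is bounded.

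\emph{The scales $k\ge k(x)$.} Let $F(x):=\|f(x,\cdot)\|_p$. Fix a selected set $X$, with its $a$ and $q$, and put
$$\mathcal V_X:=\{Q\in\mathcal P_m:\ Q^m+a\cdot Q'=q\}.$$
For $x\in X$, replace $Q_x$ by $(Q_x',q-a\cdot Q_x')\in\mathcal V_X$. By \eqref{eq:slab} and \eqref{eq:grad}, this changes $Q_x(z)-Q_x(x)$ by $O(\delta/\lambda)e_m$ for $z\in3I_X$. Such a translation changes $S_\lambda f(z,\cdot)$ by $O(\delta F(z))$ in $L^p(dy)$. The total error at $x$ is thus $O(\delta NMF(x))=O(MF(x))$, which is acceptable.

Given $h$, define $\tilde h(z,y',s):=h(z,y',s+q(z)-a\cdot y')$. For $Q\in\mathcal V_X$,
$$T_k^Qh(x,y)=\big[T_k^{Q'}\tilde h(\cdot,\cdot,s)\big](x,y'),\qquad s:=y_m+a\cdot y'-q(x).$$
These changes of variable preserve measure. The inductive hypothesis, Fubini's theorem in $s$ and \eqref{eq:sup} show that Lemma \ref{lem:horizontal} applies to $\mathcal V_X$, with $r=p$, the operator $S_\infty$ and $B\la1$. We apply it to $h:=\one_{3I_X}S_\lambda f$. Using \eqref{eq:thin} for the second term, we get
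$$\int_X(\Gamma h)^p\la L^p\int_X\big[M(F^\rho)\big]^{p/\rho}+N^{3p}2^{-L}\int_{3I_X}F^p .$$
The sets $X$ are disjoint, and $\sum_X\one_{3I_X}\ls N/\mu\le N^C$. Since $p/\rho-1\approx1/\log N$, the maximal theorem gives $\|[M(F^\rho)]^{1/\rho}\|_p\ls\log N\,\|F\|_p$. Choose $L$ to be a large multiple of $\log N$ and sum over $X$. This completes the proof.
\end{proof}

\subsection{$L^p(\R^{n+m})$ estimate for the operator $T$}\label{sec:3.2}

Fix a field with finite range. A \emph{system of size $J$} consists of two pieces of data. The first is a partition of each $I\in\D_k$, $0\le k<N$, into at most $J$ measurable \emph{classes}. The second is a choice of bodies $G_k(x)$, constant on each class of generation $k$. We require that
\begin{enumerate}
\item[\rm(a)] $2G_{k+1}(x)\subset G_k(x)$;
\item[\rm(b)] if $x$ and $x'$ lie in the same class of $I\in\D_k$, then
$$(Q_x-Q_{x'})(z)-(Q_x-Q_{x'})(z')\in G_k(x)\qquad\text{for all }z,z'\in3I .$$
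\end{enumerate}
Let $\Pi_k^x$ be the operators \eqref{eq:Pi} for the bodies $G_k(x)$, and define the linear operator
$$\widetilde Tf(x,\cdot):=\sum_k\Pi_k^x\big[T_kf(x,\cdot)\big].$$
It commutes with every $S_\lambda$. The first proposition says that $\widetilde T$ can be made to approximate $T$ on any given function. The second estimates $\widetilde T$ on all functions.

\begin{proposition}\label{prop:system}
Let $f\in L^2(\R^{n+m})$ and $0<\delta<1$. There is a system of size at most $(N/\delta)^C$ such that $\|(T-\widetilde T)f\|_2\ls N\delta\|f\|_2$.
\end{proposition}

\begin{proposition}\label{prop:vector}
Let $1<q,r<\infty$, $p:=qr\le s<\infty$ and $\Lambda\subset2^{\mathbb Z}\cup\{\infty\}$. Suppose that
$$\|\mathcal M\|_{q\to q}\la1\qquad\text{and}\qquad\sup_{\lambda\in\Lambda}\|TS_\lambda\|_{r\to r}\la1,$$
uniformly over admissible kernels and fields. Then, for every system of size $J\le N^{C_0}$,
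$$\|(\widetilde TS_\lambda^2h_\lambda)_{\lambda\in\Lambda}\|_{L^p(\ell^s)}\la\|(h_\lambda)_{\lambda\in\Lambda}\|_{L^p(\ell^s)},$$
where the constants may also depend on $C_0$.
\end{proposition}

We first use the propositions to finish the induction.

\begin{proof}[Proof of Theorem \ref{thm:dyadic}]
Theorem \ref{thm:annulus} and \eqref{eq:LP} show that $2$ is $m$-good.

Let $p\in(1,\infty)$, and suppose that $\|\widetilde T\|_{p\to p}\la1$ for all systems whose size is bounded by a fixed power of $N$. We claim that every exponent strictly between $2$ and $p$ is then $m$-good. Let $f$ be the indicator of a set of finite measure, and take the system of Proposition \ref{prop:system} with $\delta:=N^{-1/\vartheta_p}$. By \eqref{eq:trivial}, $T-\widetilde T$ has norm $O(N)$ on $L^1$ and on $L^\infty$. H\"older's inequality gives
$$\|(T-\widetilde T)f\|_p\ls N\delta^{\vartheta_p}\|f\|_p=\|f\|_p .$$
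So $T$ is of restricted type $(p,p)$ with constant $\la1$. The claim follows by Marcinkiewicz interpolation with $L^2$.

\emph{The case $p>2$.} By Lemma \ref{lem:max} and the trivial $L^\infty$ bound, $\|\mathcal M\|_{q\to q}\la1$ for all $q\ge2$. Apply Proposition \ref{prop:vector} with $\Lambda=\{\infty\}$, $r=2$ and $s=2q$. It gives $\|\widetilde T\|_{2q\to2q}\la1$ for all $q\ge2$. Hence every $p>2$ is $m$-good.

\emph{The case $p<2$.} Suppose that $q\in(1,2]$ is $m$-good, and let $1<r<2$. Consider the linear map
$$(h_\lambda)_{\lambda\in2^{\mathbb Z}}\mapsto(\widetilde TS_\lambda^2h_\lambda)_{\lambda\in2^{\mathbb Z}}.$$
By \eqref{eq:vert1}, applied for each $x$, and Theorem \ref{thm:annulus}, it has norm $\la1$ on $L^r(\ell^r)$. By Theorem \ref{thm:annulus}, Lemma \ref{lem:max} and Proposition \ref{prop:vector}, it has norm $\la1$ on $L^{qr}(\ell^s)$ for every finite $s>4$. Complex interpolation bounds it on $L^p(\ell^2)$, where
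$$\frac12=\frac{1-t}r+\frac ts,\qquad\frac1p=\frac{1-t}r+\frac t{qr}.$$
Taking $h_\lambda:=S_\lambda f$ and using \eqref{eq:LP}, we obtain $\|\widetilde T\|_{p\to p}\la1$. As $r\to1$ and $s\to\infty$, we have $t\to\frac12$ and $\frac1p\to\frac12(1+\frac1q)$. By the claim, $p$ is $m$-good whenever
$$\frac12\le\frac1p<\frac12\Big(1+\frac1q\Big).$$
Starting from $q=2$, we reach any given $p\in(1,2)$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
Put $\Delta:=\delta^{-2d}$ and $L:=\lceil\delta^{-4}\rceil$. A \emph{test} for a cube $I$ is a pair $(\eta,x')\in\R^m\times I$. We say that $x\in I$ \emph{accepts} this test if $\|\eta\cdot(Q_x-Q_{x'})\|_I\le\Delta$.

\emph{Step 1: choice of the tests.} Fix $I\in\D_k$, and let
$$b(\eta):=\frac1{|I|}\int_{3I}|\widehat f(z,\eta)|^2\,dz,\qquad\mu(x,\eta):=\frac{|\{x'\in I:\ x\text{ accepts }(\eta,x')\}|}{|I|}.$$
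If $\int b=0$, then $T_kf=0$ on $I\times\R^m$ and we choose no tests. Otherwise, draw independent tests $(\eta_i,x_i)$, $0\le i\le L$, with density proportional to $b(\eta)\,d\eta\,dx'$. For $x\in I$, let $v_i(x):=\eta_i$ if $x$ accepts the $i$th test, and $v_i(x):=0$ if not. Put
$$V(x):=\Big\{\sum_{i=1}^Lc_iv_i(x):\ \sum_{i=1}^L|c_i|\le m\Big\}.$$

Among any $L+1$ vectors in $\R^m$, choose a basis of their span that has maximal volume. By Cramer's rule, each remaining vector is a combination of this basis with coefficients in $[-1,1]$. For fixed $x$, the vectors $v_0(x),\dots,v_L(x)$ are independent and identically distributed. By symmetry, the probability that $v_0(x)\notin V(x)$ is therefore at most $m/(L+1)$. Given the tests $1,\dots,L$, the same probability equals
$$\Big(\int b\Big)^{-1}\int_{\eta\notin V(x)}b(\eta)\mu(x,\eta)\,d\eta .$$
Integrating in $x$, we can fix $L$ tests for $I$ such that
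\begin{equation}\label{eq:sample}
\int_I\int_{\eta\notin V(x)}b(\eta)\mu(x,\eta)\,d\eta\,dx\le m\delta^4|I|\int b .
\end{equation}

For each $\eta$, the set $E:=\{x\in I:\mu(x,\eta)\le\delta^2\}$ satisfies the hypothesis of Lemma \ref{lem:TT} with $q_x=\eta\cdot Q_x$ and $\mu=\delta^2$. Thus
$$\int_E|\widehat{T_kf}(x,\eta)|^2\,dx\ls\delta^2|I|b(\eta).$$
Where $\mu(x,\eta)>\delta^2$, we use the trivial bound $|\widehat{T_kf}(x,\eta)|^2\ls b(\eta)$ together with \eqref{eq:sample}. Altogether,
\begin{equation}\label{eq:missed}
\int_I\int_{\eta\notin V(x)}|\widehat{T_kf}(x,\eta)|^2\,d\eta\,dx\ls\delta^2\int_{3I}\|f(z,\cdot)\|_2^2\,dz .
\end{equation}

\emph{Step 2: the bodies.} Let $G_k(x)$ be the set of $y\in\R^m$ such that $|y|\le2^{-k}R_0$ and
$$|\eta\cdot y|\le2^{j-k}\delta$$
whenever $j\le k$ and $(\eta,x')$ is a chosen test of $I_j(x)$ that $x$ accepts. Here $R_0>0$ depends only on the cube $I_0(x)$. We take it so large that $3\sqrt n\,|\nabla(Q-\bar Q)|\le R_0$ on $3I_0(x)$ for any two values $Q,\bar Q$ of the field. Property (a) is clear.

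For $\eta\in V(x)$ and $y\in4G_k(x)$, we have $|\eta\cdot y|\le4m\delta$. So the symbol of $\Pi_k^x$ is $1+O(\delta)$ on $V(x)$, and it is bounded by $1$ everywhere. Summing \eqref{eq:missed} over $I\in\D_k$ gives $\|T_kf-\Pi_k^xT_kf\|_2\ls\delta\|f\|_2$. Summing over $k$ gives the required approximation.

\emph{Step 3: the classes.} Fix $I\in\D_k$. Let $(\eta,x')$ be a chosen test of a cube $I_j\in\D_j$ with $I_j\supset I$. The coefficients $c_\beta(Q)$, $\beta\ne0$, that define $\|\eta\cdot(Q-Q_{x'})\|_{I_j}$ are affine functions of $Q\in\mathcal P_m$. Let $H:=\lceil C_1\Delta/\delta\rceil$, where $C_1$ is a large constant. Consider the affine functions
$$c_\beta(Q)-\nu\Delta/H,\qquad\nu\in\mathbb Z,\quad|\nu|\le H,$$
for all $\beta$, all $j\le k$ and all chosen tests of $I_j$. There are $O(NLH)$ of them, on a space of fixed dimension. Hence they have at most $(N/\delta)^C$ sign patterns, counting zero as a sign. We put two points of $I$ in the same class if the field has the same sign pattern at both.

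Let $x$ and $\bar x$ be in the same class. They accept the same tests, so $G_k(x)=G_k(\bar x)$. For an accepted test $(\eta,x')$ of $I_j$, we have
$$\|\eta\cdot(Q_x-Q_{\bar x})\|_{I_j}\le\Delta/H\le\delta/C_1 .$$
By \eqref{eq:grad}, the oscillation of $\eta\cdot(Q_x-Q_{\bar x})$ on $3I$ is at most $2^{j-k}\delta$ if $C_1$ is large. Together with the choice of $R_0$, this proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vector}]
Apply \eqref{eq:vert2} for each $x$, and then Minkowski's inequality in $\theta$. The factors $e(l\theta)$ can be absorbed in the kernels. So it suffices to prove, for arbitrary admissible kernels, that
\begin{equation}\label{eq:goal}
\|(\max_kW_k^\lambda)_\lambda\|_{L^p(\ell^s)}\la\|(h_\lambda)_\lambda\|_{L^p(\ell^s)},\qquad
W_k^\lambda:=\Big(\Av_{4G_k(x)}\Big|\sum_{l\ge k}T_lS_\lambda^2h_\lambda\Big|^r\Big)^{1/r}.
\end{equation}

We shall use the following fact. If a supremum of positive linear operators is bounded on $L^q$, then it is bounded on $L^q(\ell^t)$ for $q\le t\le\infty$, with the same norm. This is clear for $t=q$ and $t=\infty$, and the other cases follow by linearization and interpolation.

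Let $g_\lambda$ be the Hardy--Littlewood maximal function of $|h_\lambda|^r$ in the variable $y_m$. Since $q=p/r\le s/r$, the fact just stated gives
\begin{equation}\label{eq:g}
\|(g_\lambda^{1/r})_\lambda\|_{L^p(\ell^s)}\ls\|(h_\lambda)_\lambda\|_{L^p(\ell^s)} .
\end{equation}

\emph{Step 1: localization to a tube.} Fix a class $X$ of a cube $I\in\D_k$. Let $G$ be its body, and let $Q_X$ be the value of the field at one of its points. Let $\sigma:=[-1/\lambda,1/\lambda]e_m$, which is $\{0\}$ if $\lambda=\infty$, and put $c:=c(4G,\sigma)$. For $b\in\R^m$, define
$$h_{\lambda,b}(z,w):=h_\lambda(z,w)\,\one_{3I}(z)\,\one_{b+Q_X(z)+5G+2\sigma}(w),\qquad F_{\lambda,b}(z):=c^{1/r}\|h_{\lambda,b}(z,\cdot)\|_r .$$
Since $c\ls c(5G,2\sigma)$, Lemma \ref{lem:segment} gives
\begin{equation}\label{eq:F}
F_{\lambda,b}(z)^r\ls\one_{3I}(z)\,\Av_{10G}\,g_\lambda(z,b+Q_X(z)).
\end{equation}

Let $x\in X$, $y\in\R^m$ and $b:=y-Q_X(x)$. We have $|S_\lambda u|^r\ls\Av_\sigma|u|^r$ for any $u$. Using this for one factor $S_\lambda$, and then Lemma \ref{lem:segment}, we get
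$$W_k^\lambda(x,y)^r\ls c\int_{y+4G+\sigma}\Big|\sum_{l\ge k}T_l^{Q_x}S_\lambda h_\lambda(x,w)\Big|^rdw .$$
By (b), the integral involves only values of $h_\lambda$ at points where $h_\lambda=h_{\lambda,b}$. Hence
$$W_k^\lambda(x,y)\ls c^{1/r}\,\Gamma h_{\lambda,b}(x),$$
where $\Gamma$ is the operator of Lemma \ref{lem:horizontal} with $\mathcal V=\mathcal P_m$. By hypothesis and \eqref{eq:sup}, that lemma applies with $B\la1$. Thus, for any integer $L\ge1$,
\begin{equation}\label{eq:split}
W_k^\lambda(x,y)\la L\max_l\langle F_{\lambda,b}\rangle_{3I_l(x),\rho}+\mathcal E_X^\lambda(x,b),
\end{equation}
where, for each fixed $b$,
$$\mathcal E_X^\lambda(x,b)\le N^2\sum_l\langle F_{\lambda,b}\rangle_{3I_l(x),\rho}\one_{E_{l,\lambda,b}}(x),$$
and $E_{l,\lambda,b}$ has density at most $2^{-L}$ in each cube of $\D_l$. We take $\mathcal E_X^\lambda$ to be the positive part of the difference between $c^{1/r}\Gamma h_{\lambda,b}(x)/(CB\log N)$ and the first term on the right of \eqref{eq:split}. It is then jointly measurable in $(x,b)$.

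\emph{Step 2: the main term.} Since $F_{\lambda,b}$ is supported in $3I$, the maximum in \eqref{eq:split} is attained at some $l\ge k$. For $z\in3I$, property (b) gives
$$b+Q_X(z)\in y+Q_x(z)-Q_x(x)+G .$$
Because $\rho\le r$, it follows from \eqref{eq:F} that
$$\max_l\langle F_{\lambda,b}\rangle_{3I_l(x),\rho}\ls\Big(\max_j\Av_{11G_j(x)}[\mathcal Mg_\lambda(x,\cdot)](y)\Big)^{1/r}.$$
The right side does not depend on $k$ or $X$.

For fixed $x$, the bodies $11G_j(x)$ are nested. By the Vitali covering argument, $\max_j\Av_{11G_j(x)}$ is of weak type $(1,1)$ with constant $3^m$, and so is bounded on $L^q(\R^m)$ uniformly in $x$. Combine this with the hypothesis on $\mathcal M$, the fact about positive operators and \eqref{eq:g}. The main terms contribute $\la L\|(h_\lambda)_\lambda\|_{L^p(\ell^s)}$ to \eqref{eq:goal}.

\emph{Step 3: the error term.} For fixed $b$, inequality \eqref{eq:thin} and Minkowski's inequality, with $\rho\le p\le s$, give
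$$\|(\mathcal E_X^\lambda(\cdot,b))_\lambda\|_{L^p(\R^n;\ell^s)}\ls N^32^{-L/s}\|(F_{\lambda,b})_\lambda\|_{L^p(\R^n;\ell^s)} .$$
Raise this to the power $p$ and integrate in $b$. By \eqref{eq:F}, and because $\Av_{10G}$ is a contraction on $L^{p/r}(\ell^{s/r})$,
$$\|(\mathcal E_X^\lambda)_\lambda\|_{L^p(\R^{n+m};\ell^s)}^p\ls\big(N^32^{-L/s}\big)^p\,\|(g_\lambda^{1/r})_\lambda\|^p_{L^p(3I\times\R^m;\ell^s)} .$$
For fixed $x$, the change of variable from $y$ to $b$ preserves measure. The classes of one generation are disjoint, each cube has at most $J$ of them, and there are $N$ generations. By \eqref{eq:g}, the error terms therefore contribute
$$\la N^4J^{1/p}2^{-L/s}\|(h_\lambda)_\lambda\|_{L^p(\ell^s)}$$
to \eqref{eq:goal}. Since $J\le N^{C_0}$, we can choose $L\approx\log N$ so that $N^4J^{1/p}2^{-L/s}\le1$. This proves \eqref{eq:goal} and the proposition, and with it Theorems \ref{thm:dyadic}, \ref{thm:H} and \ref{thm:M}.
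\end{proof}

\end{document}
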